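\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Herm}{\mathbb{H}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\begin{document}

\title{Convex Pairs and the Kadison--Singer Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the theorem with which Marcus, Spielman and
Srivastava solved the Kadison--Singer problem, with their bound
$(1+\sqrt{\epsilon})^2$. The proof uses no interlacing, no real stable or
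hyperbolic polynomials, and no real rootedness. It applies to summands of
any rank.

It rests on the observation that, in a rank one direction, their barrier
function is the reciprocal of the distance to the boundary of a convex set.
The barrier function is therefore convex, and one of its sublevel sets
serves as the next convex set in an induction.
\end{abstract}

\section{Introduction}\label{sec:intro}

The following question goes back to a 1959 paper of Kadison and
Singer~\cite{KS}.

\begin{question}[Kadison--Singer Problem]\label{q:ks}
Is each pure state on the algebra of diagonal operators in $B(\ell_2)$ the
restriction of exactly one pure state on $B(\ell_2)$?
\end{question}

Weaver~\cite{Weaver} and Anderson~\cite{Anderson}, respectively, showed that
each of the next two finite-dimensional statements implies that the answer
is yes.

\begin{conjecture}[$KS_2$]\label{conj:weaver}
For some $\eta\ge 2$ and $\theta>0$, every finite family of vectors
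$w_i\in\C^d$ with $\norm{w_i}\le 1$ and $\sum_i w_iw_i^*=\eta I$ can be
split into two parts, on each of which
$\norm{\sum w_iw_i^*}\le\eta-\theta$.
\end{conjecture}

\begin{conjecture}[Paving]\label{conj:paving}
To each $\epsilon>0$ there corresponds an integer $r$ with the following
property. Given a Hermitian matrix $T$ with zero diagonal, the identity can
be written as a sum of $r$ diagonal projections $P$, each satisfying
$\norm{PTP}\le\epsilon\norm{T}$.
\end{conjecture}

In 2013, Marcus, Spielman and Srivastava derived both conjectures from the
following result~\cite[Theorem 1.4]{MSS}.

\begin{theorem}\label{thm:mss}
Let $\epsilon>0$, and let $v_1,\dots,v_m\in\C^d$ be independent, finitely
supported random vectors with $\sum_i\E v_iv_i^*=I$ and
$\E\norm{v_i}^2\le\epsilon$ for every $i$. Then, with positive probability,
\[
  \norm{\sum_{i=1}^m v_iv_i^*}\le(1+\sqrt\epsilon)^2 .
\]
\end{theorem}

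Their proof expresses the expected characteristic polynomial through
differential operators, and shows that it is real rooted using the theory of
real stable polynomials. An interlacing family then produces an outcome
whose norm is at most its largest root. That root is bounded by a barrier
argument, which requires certain barrier functions to be monotone and
convex. In~\cite{MSS} these two properties come from the Helton--Vinnikov
theorem~\cite{HV}. Tao~\cite{Tao} gave an elementary derivation of them from
real stability, and they also follow from the theory of hyperbolic
polynomials~\cite{BGLS,Branden}. These simplified proofs, like the
expositions~\cite{Timotin,Bownik}, still pass through real rootedness and
interlacing.

Solutions of the Kadison--Singer problem that avoid interlacing appeared in
2026. Ezeunala and Jiang~\cite{EJ}, Kathuria~\cite{Kathuria}, Song and
Yue~\cite{SY}, and Jadbabaie, Saberi and Sra~\cite{JSS} gave polynomial time
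algorithms, and Akbas and Sra~\cite{AS} gave a proof through small-ball
inequalities. The simplest argument of this kind that we know is the one
communicated by Bansal~\cite{Bansal}, who credits it to Astra~6.3. It is a
second-order analysis of a walk on fractional signings. These works bound
a discrepancy by a constant multiple of $\sqrt\epsilon$. To our knowledge,
they do not recover Theorem~\ref{thm:mss} as stated.

We prove Theorem~\ref{thm:mss} by a short induction on convex sets. The
induction places no restriction on rank, so it also gives the following
extension, which is essentially due to Cohen~\cite{Cohen} and
Br\"and\'en~\cite{Branden}. The proof is completed in
Section~\ref{sec:barrier}.

\begin{theorem}\label{thm:general}
Let $\epsilon>0$, and let $X_1,\dots,X_m$ be independent, finitely supported
random positive semidefinite $d\times d$ matrices with
$\sum_i\E X_i\preceq I$ and $\E\Tr X_i\le\epsilon$ for every $i$. Then, with
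positive probability,
\[
  \norm{\sum_{i=1}^m X_i}<(1+\sqrt\epsilon)^2 .
\]
\end{theorem}

Theorem~\ref{thm:mss} follows on taking $X_i=v_iv_i^*$, whose trace is
$\norm{v_i}^2$. As in~\cite{MSS}, one obtains a statement about partitions.

\begin{corollary}\label{cor:partition}
Let $\alpha>0$, and suppose that $u_1,\dots,u_m\in\C^d$ satisfy
$\sum_i u_iu_i^*\preceq I$ and $\norm{u_i}^2\le\alpha$. For every positive
integer $r$, the indices can be divided into sets $S_1,\dots,S_r$ with
\[
  \Bigl\|\sum_{i\in S_j}u_iu_i^*\Bigr\|
  \le\Bigl(\frac1{\sqrt r}+\sqrt\alpha\Bigr)^2
  \qquad\text{for every } j.
\]
\end{corollary}

With $r=2$, $\alpha=1/18$ and $u_i=w_i/\sqrt{18}$, this is
Conjecture~\ref{conj:weaver} for $\eta=18$ and $\theta=2$.
Conjecture~\ref{conj:paving} is deduced in Section~\ref{sec:paving}.

\begin{proof}[Proof of Corollary~\ref{cor:partition}]
Place each index $i$ in one of the sets $S_j$, independently and uniformly
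at random. Let $X_i$ be the matrix with $r$ diagonal blocks that has
$ru_iu_i^*$ in the chosen block and zeros elsewhere. Then
$\sum_i\E X_i\preceq I$ and $\Tr X_i\le r\alpha$, and block $j$ of
$\sum_iX_i$ is $r\sum_{i\in S_j}u_iu_i^*$. Apply Theorem~\ref{thm:general}
with $\epsilon=r\alpha$ and divide by $r$.
\end{proof}

\section{Overview}\label{sec:overview}

We work with a convex set $K$ of matrices, together with a polynomial $p$
that is positive on $K$, vanishes on its boundary, and is affine in every
rank one direction. The first example is the positive definite cone with the
determinant. One step of Newton's method finds the zero of an affine
function exactly. So, if $R$ is positive semidefinite of rank one, then
$p/\partial_Rp$ is the time it takes to leave $K$ when moving with velocity
$-R$. This time is a concave function of the starting point, because $K$ is
convex. Taking reciprocals and adding, we find that $\partial_Ap/p$ is
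convex for every positive semidefinite $A$.

Now let $A=\E X$, and let $L$ be the part of $K$ where $\partial_Ap/p<1$.
This is again a convex set, and $p-\partial_Ap$ is a polynomial that goes
with it. Moreover, from any point of $L$ one can subtract some value of $X$
and remain in $K$. Passing from $K$ to $L$ thus disposes of one random
summand. Section~\ref{sec:pairs} establishes this geometry. In
Section~\ref{sec:barrier} we show that $L$ is large enough, and carry out
the induction.

Several ingredients come from earlier work. The operators $1-\partial_A$,
the barrier functions, the calculation in Lemma~\ref{lem:shift} and the
final choice of parameters are those of~\cite{MSS}, which builds on Batson,
Spielman and Srivastava~\cite{BSS}. We write them with directional
derivatives, as Br\"and\'en~\cite{Branden} does. For a hyperbolic polynomial
$p$, the concavity of $p/\partial_Ap$ is known~\cite{BGLS}, and
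in~\cite[Theorem 3.1]{Branden} it is read off from an auxiliary cone that is
convex by G{\aa}rding's theorem. Fang and Ma~\cite{FM} study polynomials
with convex, upward closed positivity regions as a generalization of real
stable polynomials, and Definition~\ref{def:pair} is a matrix analogue of
their multi-affine case. The plan of modifying a convex set once for each
summand, and then making the choices in reverse order, is familiar from
Banaszczyk's vector balancing theorem~\cite{Banaszczyk}.

What we believe to be new is that convexity of the set and convexity of the
barrier functions prove each other inductively, and that this alone is
enough to select the outcome. The three lemmas of Section~\ref{sec:pairs}
replace real stability, the formula for the expected characteristic
polynomial, interlacing families, and the Helton--Vinnikov theorem or its
substitutes. The proof relies on no outside results beyond the textbook
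facts listed next.

\section{Preliminaries}\label{sec:prelim}

Let $\Herm$ be the real vector space of $d\times d$ Hermitian matrices. Open
sets and boundaries are taken in $\Herm$. We write $B\succeq0$ when $B$ is
positive semidefinite. For a smooth function $f$ on an open subset of
$\Herm$, put
\[
  \partial_Bf(M)=\frac{d}{dt}f(M+tB)\Big|_{t=0}.
\]
These derivatives are linear in $B$ and commute with one another. We call
$f$ \emph{nonincreasing} if $f(M+A)\le f(M)$ whenever $A\succeq0$, and we
define \emph{nondecreasing} likewise. A \emph{value} of a finitely supported
random matrix is a matrix that it equals with positive probability.

\subsection{Convex Functions}

The reciprocal of a positive concave function is convex, since $1/x$ is
convex and decreasing for $x>0$. A differentiable convex function lies above
its tangent lines: if $N$ and $N-\delta A$ are in its domain, then
\begin{equation}\label{eq:tangent}
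  f(N)-\delta\,\partial_Af(N)\le f(N-\delta A).
\end{equation}

\subsection{Facts about Matrices}

By the spectral theorem, every nonzero $B\succeq0$ is a sum of positive
semidefinite matrices of rank one. If $R\in\Herm$ has rank one, then
$\det(M+tR)$ is an affine function of $t$, because in an eigenbasis of $R$
only one entry depends on $t$. Finally, diagonalizing $B\in\Herm$ shows that
\begin{equation}\label{eq:trace}
  (\partial_B\det)(tI)=t^{d-1}\Tr B .
\end{equation}

\section{Convex Pairs}\label{sec:pairs}

\begin{definition}\label{def:pair}
Let $p$ be a real polynomial on $\Herm$, and let $K\subseteq\Herm$ be an open
convex set consisting of positive definite matrices. We call $(p,K)$ a
\emph{convex pair} if
\begin{enumerate}
\item[(i)] $M+A\in K$ whenever $M\in K$ and $A\succeq0$;
\item[(ii)] $p>0$ on $K$, and $p=0$ on the boundary of $K$;
\item[(iii)] $\partial_R^2p$ is identically zero for every $R\succeq0$ of
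rank one.
\end{enumerate}
The \emph{barrier function} of the pair in direction $B$ is the function on
$K$ given by
\[
  \Phi_p^B=\frac{\partial_Bp}{p}=\partial_B\log p .
\]
\end{definition}

The determinant and the cone of all positive definite matrices form a convex
pair. Note that $\Phi_p^B$ is linear in $B$. In a rank one direction, it is
determined by the set $K$ alone.

\begin{lemma}\label{lem:exit}
Let $(p,K)$ be a convex pair, let $M\in K$, and let $R\succeq0$ have rank
one. Then $\{t\ge0: M-tR\in K\}$ is an interval $[0,\tau_R(M))$ with
$0<\tau_R(M)<\infty$, and
\[
  \Phi_p^R(M)=\frac1{\tau_R(M)} .
\]
\end{lemma}

\begin{proof}
The first claim holds because $K$ is open and convex, and $M-tR$ is not
positive definite for large $t$. With $\tau=\tau_R(M)$, the matrix
$M-\tau R$ is on the boundary of $K$. By (ii) and (iii),
\[
  0=p(M-\tau R)=p(M)-\tau\,\partial_Rp(M).\qedhere
\]
\end{proof}

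\begin{lemma}\label{lem:convex}
Let $(p,K)$ be a convex pair and let $B\succeq0$.
\begin{enumerate}
\item[(a)] The function $\Phi_p^B$ is nonnegative, nonincreasing and convex
on $K$.
\item[(b)] If $M\in K$ and $\Phi_p^B(M)<1$, then $M-B\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are trivial for $B=0$. Otherwise write $B=\sum_jR_j$, where each
$R_j\succeq0$ has rank one.

(a) Let $R$ be one of the $R_j$, and let $M,N\in K$ and $s,t\ge0$. If $M-sR$
and $N-tR$ lie in $K$, then for $0\le\lambda\le1$ so does
\[
  \lambda M+(1-\lambda)N-\bigl(\lambda s+(1-\lambda)t\bigr)R .
\]
Hence $\tau_R$ is concave. If $M-sR\in K$ and $A\succeq0$, then
$M+A-sR\in K$ by (i). Hence $\tau_R$ is nondecreasing. It follows that
$\Phi_p^B=\sum_j1/\tau_{R_j}$ is positive, nonincreasing and convex.

(b) Put $\lambda_j=\Phi_p^{R_j}(M)/\Phi_p^B(M)$. These numbers are positive
and sum to $1$. As $\Phi_p^B(M)<1$, Lemma~\ref{lem:exit} gives
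$1/\lambda_j<\tau_{R_j}(M)$. Thus
$M-B=\sum_j\lambda_j\,(M-R_j/\lambda_j)$ is a convex combination of points
of $K$.
\end{proof}

Having obtained convex functions from a convex set, we use them to obtain
the next convex set.

\begin{lemma}\label{lem:next}
Let $(p,K)$ be a convex pair, let $A\succeq0$, and define
\begin{equation}\label{eq:next}
  q=p-\partial_Ap,\qquad L=\{M\in K:\Phi_p^A(M)<1\}.
\end{equation}
Then $(q,L)$ is a convex pair.
\end{lemma}

\begin{proof}
Since $\Phi_p^A$ is continuous, convex and nonincreasing, the set
$L\subseteq K$ is open, convex and satisfies (i). Property (iii) holds
because $\partial_R^2q=(1-\partial_A)\partial_R^2p=0$.

It remains to check (ii). On $K$ we have $q=(1-\Phi_p^A)\,p$ and
$\Phi_p^A\ge0$, so $0<q\le p$ on $L$. Let $M$ be a boundary point of $L$. By
continuity, $0\le q(M)\le p(M)$. If $M\in K$, then $q(M)\le0$ because
$M\notin L$. If $M\notin K$, then $M$ is a boundary point of $K$, and
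$p(M)=0$. In both cases $q(M)=0$.
\end{proof}

\begin{remark}
Convex pairs need not come from real stable polynomials. Since $\log\det$ is
concave and nondecreasing on positive definite matrices, the polynomial
$p=\det-1$ forms a convex pair with the set of positive definite matrices of
determinant greater than $1$. Yet $p(xI)=x^d-1$ has nonreal roots when
$d\ge3$.
\end{remark}

\section{The Barrier Argument}\label{sec:barrier}

Replacing $p$ by $p-\partial_Ap$ can increase the barrier functions. The
next lemma shows that a step in the direction $A$ makes up for the increase.
Its proof is the calculation of~\cite[Lemma 5.10]{MSS}.

\begin{lemma}\label{lem:shift}
Let $(p,K)$ be a convex pair, let $A\succeq0$, and define $(q,L)$
by~\eqref{eq:next}. Suppose that $M\in K$ and $\delta>0$ satisfy
$\Phi_p^A(M)\le1-1/\delta$. Then $M+\delta A\in L$, and
\[
  \Phi_q^B(M+\delta A)\le\Phi_p^B(M)\qquad\text{for every }B\succeq0 .
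\]
\end{lemma}

\begin{proof}
Let $N=M+\delta A$, which lies in $K$ by (i). Lemma~\ref{lem:convex}(a)
gives $1-\Phi_p^A(N)\ge1/\delta$, and in particular $N\in L$. On $L$ we have
$\log q=\log p+\log(1-\Phi_p^A)$. Differentiate this in the direction $B$,
and use
$\partial_B\Phi_p^A=\partial_B\partial_A\log p=\partial_A\Phi_p^B$, to get
\[
  \Phi_q^B(N)
  =\Phi_p^B(N)-\frac{\partial_A\Phi_p^B(N)}{1-\Phi_p^A(N)}
  \le\Phi_p^B(N)-\delta\,\partial_A\Phi_p^B(N)
  \le\Phi_p^B(M).
\]
The first inequality holds because $\Phi_p^B$ is nonincreasing, so that
$\partial_A\Phi_p^B(N)\le0$. The second is~\eqref{eq:tangent} for the convex
function $\Phi_p^B$.
\end{proof}

We now choose the values of the random matrices. Stating the result for all
convex pairs lets us prove it by a single induction.

\begin{theorem}\label{thm:pairs}
Let $(p,K)$ be a convex pair, and let $X_1,\dots,X_m$ be finitely supported
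random positive semidefinite matrices with expectations $A_1,\dots,A_m$.
Suppose that $M\in K$ and $\delta>0$ satisfy
$\Phi_p^{A_i}(M)\le1-1/\delta$ for every $i$. Then there are values $W_i$ of
the $X_i$ such that
\[
  M+\sum_{i=1}^m(\delta A_i-W_i)\in K .
\]
\end{theorem}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Let $(q,L)$ be the
convex pair given by Lemma~\ref{lem:next} with $A=A_m$. By
Lemma~\ref{lem:shift}, the hypotheses of the theorem hold for the pair
$(q,L)$, the point $M+\delta A_m$, and the matrices $X_1,\dots,X_{m-1}$. So
there are values $W_1,\dots,W_{m-1}$ for which
\[
  N=M+\delta A_m+\sum_{i=1}^{m-1}(\delta A_i-W_i)
\]
lies in $L$. By the definition of $L$, this says that $N\in K$ and
\[
  \E\Phi_p^{X_m}(N)=\Phi_p^{A_m}(N)<1 .
\]
Some value $W_m$ of $X_m$ therefore has $\Phi_p^{W_m}(N)<1$, and
Lemma~\ref{lem:convex}(b) gives $N-W_m\in K$.
\end{proof}

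\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $p=\det$, let $K$ be the positive definite cone, and put
\[
  A_i=\E X_i,\qquad t=\epsilon+\sqrt\epsilon,\qquad
  \delta=1+\sqrt\epsilon .
\]
By~\eqref{eq:trace},
\[
  \Phi_p^{A_i}(tI)=\frac{\Tr A_i}{t}\le\frac\epsilon t=1-\frac1\delta .
\]
Theorem~\ref{thm:pairs} with $M=tI$ provides values $W_i$ of the $X_i$ such
that
\[
  0\preceq\sum_iW_i\prec tI+\delta\sum_iA_i
  \preceq(t+\delta)I=(1+\sqrt\epsilon)^2I .
\]
By independence, the event that $X_i=W_i$ for all $i$ has positive
probability.
\end{proof}

\section{The Paving Conjecture}\label{sec:paving}

For completeness we deduce Conjecture~\ref{conj:paving}, with a number of
projections within the bound $(6/\epsilon)^4$ of~\cite[Theorem 6.1]{MSS}.
The argument is a form of the reduction of Casazza, Edidin, Kalra and
Paulsen~\cite{CEKP} that is used there.

\begin{theorem}\label{thm:paving}
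For $0<\epsilon\le1$, Conjecture~\ref{conj:paving} holds with
$r=\lceil25/\epsilon^2\rceil^2$.
\end{theorem}

\begin{proof}
We may assume that $\norm T=1$. Let $s=\lceil25/\epsilon^2\rceil$ and
$G=(I+T)/2$, so that $0\preceq G\preceq I$. The columns $u_i$ of $G^{1/2}$
satisfy $\sum_iu_iu_i^*=G$ and $\norm{u_i}^2=G_{ii}=1/2$. Divide the indices
into $s$ sets using Corollary~\ref{cor:partition}. If $S$ is one of the sets
and $P$ is its diagonal projection, then
\[
  \norm{PGP}=\bigl\|G^{1/2}PG^{1/2}\bigr\|
  =\Bigl\|\sum_{i\in S}u_iu_i^*\Bigr\|
  \le\frac12+\sqrt{\frac2s}+\frac1s
  \le\frac12+\frac{5}{2\sqrt s}
  \le\frac{1+\epsilon}2 .
\]
Hence $PTP\preceq\epsilon P$. The same argument for $-T$ gives a second
partition into $s$ sets, whose projections satisfy $-PTP\preceq\epsilon P$.
Each inequality persists when $P$ is replaced by a smaller diagonal
projection. So both hold on the $s^2$ sets of the common refinement.
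\end{proof}

\section{Conclusion}\label{sec:conclusion}

When the induction in Theorem~\ref{thm:pairs} starts from the determinant,
the last polynomial it constructs is $\prod_{i}(1-\partial_{A_i})\det$. The
value of this polynomial at $xI$ is the mixed characteristic polynomial
of~\cite{MSS}. Under the hypotheses of Theorem~\ref{thm:general},
Lemmas~\ref{lem:next} and~\ref{lem:shift} and property (i) show that it is
positive for $x\ge(1+\sqrt\epsilon)^2$. The fact that its roots are real is
neither used nor recovered here.

We close with two questions. Br\"and\'en~\cite{Branden} improves the bound
when the expectations $A_i$ have small rank, using Newton's inequalities for
real rooted polynomials. Do these improvements also follow from convexity
alone? Second, unlike the arguments of~\cite{EJ,Kathuria,SY,JSS,Bansal}, our
proof does not give an efficient algorithm, since we have no fast way to
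evaluate the barrier functions. Can the sets of Section~\ref{sec:pairs} be
replaced by computationally tractable ones without losing the bound
$(1+\sqrt\epsilon)^2$?

\end{document}
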